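\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{Locally symmetric metrics need not realize\\ the minimal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Gromov \cite{Gr2} defined the \emph{minimal volume} of a closed smooth
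manifold $M$ to be
$$\MinVol(M)=\inf\{\Vol(M,g) : |K(g)|\le 1\},$$
where $K(g)$ is the sectional curvature of the Riemannian metric $g$.
For a surface $\Sigma$ the Gauss--Bonnet formula gives
$\MinVol(\Sigma)=2\pi|\chi(\Sigma)|$. Product metrics show that
\begin{equation}\label{eq:sub}
\MinVol(M\times N)\le \MinVol(M)\MinVol(N).
\end{equation}

Besson, Courtois and Gallot \cite{BCG1,BCG2} proved Gromov's conjecture
that a metric of constant curvature $-1$ realizes the minimal volume.
They deduced this from their theorem that a rank one locally symmetric
metric minimizes the normalized volume entropy. Connell and Farb
\cite{CF1} proved the corresponding entropy theorem for products of
rank one spaces of dimension at least $3$. However, the passage from
entropy to minimal volume uses Bishop's inequality, which is sharp only
in constant curvature.

For the other closed locally symmetric manifolds of noncompact type,
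the minimal volume is known to be positive \cite{CF2,LS,Bu}, and LeBrun
\cite{Le} has computed some of its variants for complex surfaces. This
leaves a basic question: \emph{is the minimal volume of such a manifold
always realized by a locally symmetric metric?} To our knowledge the
question has not been decided, in either direction, for any of these
manifolds except the real hyperbolic ones.

We show that the answer is no. Every product of two closed orientable
hyperbolic surfaces is a counterexample. So are some irreducible
manifolds of higher rank, and some of the products for which entropy
rigidity is known to hold.

\bigskip
\noindent
{\bf Statement of results. }
Let $M$ be a closed locally symmetric manifold of noncompact type. Let
$g_{\min}$ be the metric obtained by scaling each irreducible factor of
the universal cover so that its least sectional curvature is $-1$. It
has the least volume among locally symmetric metrics on $M$ with
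$|K|\le1$ (see \S\ref{sec:normal}).

\begin{main}\label{thm:A}
Let $M$ be a closed locally symmetric manifold of noncompact type of
one of the following two kinds.
\begin{enumerate}
\item $M=\Gamma\backslash(\HH^2\times Y)$, where $\dim Y>0$ and
$\Gamma<\PSL_2(\R)\times\Isom(Y)$.
\item $M=M_1\times N$, where $M_1$ is a complex hyperbolic manifold of
complex dimension $n\le\dim_\R N$ which carries $n$ holomorphic
$1$-forms that are linearly independent at some point.
\end{enumerate}
Then
$$\MinVol(M)<\Vol(M,g_{\min}).$$
In fact, every $C^\infty$ neighborhood of $g_{\min}$ contains a metric
with $|K|\le 1$ and smaller volume.
\end{main}

When one factor is a surface, the other factor can be arbitrary and the
saving is a definite proportion.

\begin{main}\label{thm:B}
For each $m\ge1$ there is $\delta_m>0$ such that
$$\MinVol(\Sigma\times N)\le(1-\delta_m)\MinVol(\Sigma)\MinVol(N)$$
for every closed orientable surface $\Sigma$ of genus at least $2$ and
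every closed connected $m$-manifold $N$.
\end{main}

\medskip
\noindent
{\bf Remarks. }
\begin{enumerate}
\item Every compact quotient of $\HH^2\times Y$ has a finite cover as
in case (1). The lattice $\Gamma$ may be irreducible.

\item Manifolds $M_1$ as in case (2) exist for every $n$
(see \S\ref{sec:ball}). For $n\ge2$ the manifold $M_1\times M_1$ is
Mostow rigid, and $g_{\min}$ is the minimizer of normalized entropy by
\cite{CF1}. It still does not realize the minimal volume.

\item Theorem~\ref{thm:B} and \eqref{eq:sub} show that a product $M$ of
$k$ closed orientable hyperbolic surfaces satisfies
$\MinVol(M)\le(1-\delta_2)^{\lfloor k/2\rfloor}\Vol(M,g_{\min})$.

\item We do not compute the minimal volume of these manifolds. Nor do
we decide whether $g_{\min}$ realizes the minimal volume of a single
complex hyperbolic manifold, or of a product of real hyperbolic
manifolds of dimension at least $3$.
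\end{enumerate}

\bigskip
\noindent
{\bf Outline of the proofs. }
Consider first $\Sigma\times N$. We let the metric on the slice
$\Sigma\times\{y\}$ move in Teichm\"uller space as $y$ moves in $N$, by
adding $\eps\re Q_y$ with $Q_y$ a holomorphic quadratic differential.
To first order this changes neither the area nor the intrinsic
curvature of the slices. But the slices acquire a trace-free second
fundamental form of size $\eps$. By the Gauss equation, the ambient
curvature of their tangent planes rises by an amount of order $\eps^2$.
We use this slack to shrink the slices.

The difficulty is that the least curved plane might tilt away from the
slice. A tilt of order $\eps$ would lower the minimum of the curvature
by order $\eps^2$, which could cancel the gain. The tilt is governed by
the Codazzi equation, and it vanishes to first order because $Q_y$ is
holomorphic. Planes far from both factors have curvature well inside
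$[-1,1]$ and cause no trouble.

The same argument applies to a complex hyperbolic factor, because its
least curved planes are the complex lines. To make the gain dominate
the other second order terms, we let $Q_y$ oscillate rapidly in $y$
with small amplitude.

\bigskip
\noindent
{\bf New features. }
Two ingredients are borrowed. The gain from the Gauss equation is the
one that gives a minimal surface in a hyperbolic $3$-manifold area at
most $2\pi|\chi|$; there too the Codazzi equation says that a quadratic
differential is holomorphic (see Uhlenbeck \cite{Uh}). The use of rapid
oscillations of small amplitude goes back to Nash \cite{Na}. What we
add is the following.
\begin{itemize}
\item The gain can be obtained on a whole foliation of a closed
manifold while keeping $|K|\le1$ on every plane.
\item No deformation of the locally symmetric structure is needed. A
holomorphic symmetric differential on a ball quotient changes the
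curvature tensor to first order, but does not change the curvature of
any complex line.
\item The leaves need not be closed. For irreducible lattices we obtain
the differentials from Poincar\'e series.
\end{itemize}

\section{Normalizing the factors}\label{sec:normal}

In a Riemannian product $X_1\times\cdots\times X_k$, let $\omega$ be a
unit decomposable bivector and let $\omega_i$ be its projection to
$\Lambda^2TX_i$. Each $\omega_i$ is decomposable, and
$$K(\omega)=\sum_iK_{X_i}(\omega_i)|\omega_i|^2,\qquad
\sum_i|\omega_i|^2\le1 .$$
So the product satisfies $|K|\le 1$ exactly when every factor does.
Volume increases with the scale of each factor. Hence $g_{\min}$ has
the least volume among the rescalings of a given locally symmetric
metric that satisfy $|K|\le1$. The number $\Vol(M,g_{\min})$ does not
depend on the locally symmetric metric we start from. This follows
from Mostow rigidity \cite{Mo}, together with the Gauss--Bonnet formula
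for the surface factors of a finite cover.

From now on $(B,g_B,J)$ denotes complex hyperbolic space of complex
dimension $n\ge1$ and holomorphic sectional curvature $-1$. For $n=1$
this is $\HH^2$ with curvature $-1$. If $P$ is a real $2$-plane with
orthonormal basis $v,w$, put
$$s(P)=\sqrt{1-\langle Jv,w\rangle^2}.$$
Then $s(P)=0$ exactly when $P$ is a complex line, and
\begin{equation}\label{eq:K0}
K_B(P)=-1+\tfrac34 s(P)^2 .
\end{equation}
Choose the sign of $w$ so that $\langle Jv,w\rangle\ge0$. Then
\begin{equation}\label{eq:near}
|w-Jv|\le 2s(P).
\end{equation}
Thus the distance from $P$ to the complex line $P'=\mathrm{span}(v,Jv)$
is at most a constant times $s(P)$.

\section{Leafwise quadratic differentials}\label{sec:diff}

\subsection{Basic properties}

In this section and the next, $Y$ is a complete connected Riemannian
manifold with $|K|\le1$, and
$$M=\Gamma\backslash(B\times Y),\qquad \Gamma<\Aut(B)\times\Isom(Y),$$
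is a closed manifold with the product metric $g_0=g_B+g_Y$. Here
$\Aut(B)$ is the group of holomorphic isometries. Write $TM=E\oplus F$,
where $E$ is tangent to the \emph{leaves} $B\times\{y\}$ and $F$ is
tangent to $Y$. The symbol $\nabla$ denotes the connection of $g_0$.

A \emph{leafwise differential} is a smooth field $Q$ of symmetric
complex bilinear forms on $E$ that is holomorphic on each leaf. In
other words
\begin{equation}\label{eq:hol}
Q(Jv,w)=iQ(v,w),\qquad \nabla_{Jv}Q=i\nabla_vQ\qquad (v,w\in E).
\end{equation}
We regard $\re Q$ as a symmetric $2$-tensor on $M$ that vanishes when
either argument lies in $F$. Since $\nabla$ is a product connection,
for $p\in T_yY$ the form $\nabla_pQ$ is again holomorphic on
$B\times\{y\}$.

\begin{lemma}\label{lem:basic}
Let $Q$ satisfy \eqref{eq:hol} on $B$, let $h=\re Q$, and let $P$ be
the complex line through a unit vector $v$.
\begin{enumerate}
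\item The form $h$ is trace-free, and $\det(h|_P)=-|Q(v,v)|^2$.
\item $(\nabla_vh)(Jv,c)=(\nabla_{Jv}h)(v,c)$ for every vector $c$.
\item The sectional curvature of $P$ in the metric $g_B+\eps h$ has
derivative zero at $\eps=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=Q(v,v)$. Then $h(v,v)=\re\tau$, $h(v,Jv)=-\im\tau$ and
$h(Jv,Jv)=-\re\tau$. This gives (1). By \eqref{eq:hol}, both sides of
(2) equal $\re\big(i(\nabla_vQ)(v,c)\big)$.

For (3), let $D\subset B$ be the totally geodesic complex disc tangent
to $P$. Its second fundamental form in $g_B+\eps h$ is $O(\eps)$. By
the Gauss equation, the derivative in question is therefore that of the
intrinsic curvature of $D$. With $k=h|_D$, the latter is
$$\tfrac12\big(\operatorname{div}\operatorname{div}k-\Delta\tr k+\tr k\big).$$
Now $k$ is the real part of a holomorphic quadratic differential on
$D$, so it is trace-free and divergence-free.
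\end{proof}

We attach two quantities to a leafwise differential. Its \emph{size}
involves only derivatives along the leaves:
$$\eta(Q)=\sup_M\big(|Q|+|\nabla^EQ|+|\nabla^E\nabla^EQ|\big).$$
Its \emph{gain} at a complex line $P\subset E$ involves only
derivatives across the leaves:
$$G_Q(P)=\frac14\sum_p|(\nabla_pQ)(v,v)|^2 .$$
Here $v\in P$ is a unit vector, and $p$ runs over an orthonormal basis
of $F$.

\begin{proposition}[Small size and definite gain]\label{prop:osc}
Let $M$ be as in either case of Theorem~\ref{thm:A}, with
$g_0=g_{\min}$. There are a nonempty open set $U\subset M$, a constant
$c>0$, and leafwise differentials $Q_\lambda$, defined for all large
$\lambda$, such that
\begin{enumerate}
\item $\eta(Q_\lambda)\to0$ as $\lambda\to\infty$, and
\item $G_{Q_\lambda}(P)\ge c$ for every complex line $P\subset E$ over
$U$.
\end{enumerate}
\end{proposition}

We treat the two cases separately.

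\subsection{A complex hyperbolic factor}\label{sec:ball}

\begin{proof}[Proof of Proposition~\ref{prop:osc} in case (2)]
Let $\alpha_1,\dots,\alpha_n$ be holomorphic $1$-forms on $M_1$ that
are independent at $x_0$. Fix $y_0\in N$. Since $\dim N\ge n$, there
are smooth real functions $f_1,\dots,f_n$ on $N$ whose differentials
are independent at $y_0$. Put
$$Q_\lambda=\frac1\lambda\sum_{j=1}^ne^{i\lambda f_j}\,
\alpha_j\otimes\alpha_j .$$
Then $\eta(Q_\lambda)=O(1/\lambda)$, and
$$4G_{Q_\lambda}(P)=\Big|\sum_je^{i\lambda f_j}\alpha_j(v)^2\,df_j\Big|^2 .$$
Near $y_0$ the Gram matrix of the $df_j$ is bounded below by some
$c_1>0$. So the right side is at least $c_1\sum_j|\alpha_j(v)|^4$.
Near $x_0$ this sum is bounded below on unit vectors $v$.
\end{proof}

Such manifolds $M_1$ exist in every dimension. By Kazhdan \cite{Ka},
there are compact arithmetic quotients of $B$ with a nonzero
holomorphic $1$-form. Lift it to a form $\alpha$ on $B$, and choose
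$x_0$ with $\alpha(x_0)\neq0$. The stabilizer of $x_0$ in $\Aut(B)$
acts irreducibly on the complex cotangent space, so the covectors
$(a^*\alpha)(x_0)$, $a\in\Aut(B)$, span that space. The commensurator
of an arithmetic lattice is dense, so we can find $n$ independent ones
with each $a$ in the commensurator. The corresponding forms $a^*\alpha$
all descend to a common finite cover.

\subsection{A hyperbolic plane factor}

\begin{proof}[Proof of Proposition~\ref{prop:osc} in case (1)]
Identify $B=\HH^2$ with the unit disc, and write
$\gamma=(\gamma_1,\gamma_2)$ for $\gamma\in\Gamma$. For a quadratic
differential $q$ on $B$, write $|q|=|q(v,v)|$, where $v$ is a
hyperbolic unit vector.

We first record a convergence statement. The function
$\rho(z)=(1-|z|^2)^2$ is integrable for hyperbolic area, and varies by
a bounded factor on each ball of radius $1$. The orbits of $\Gamma$ are
uniformly separated, since $M$ is closed. Comparing a sum with an
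integral, we see that for every bounded set $D\subset Y$ the series
\begin{equation}\label{eq:conv}
\sum_{\gamma\in\Gamma}\rho(\gamma_1x)\,\mathbf 1_D(\gamma_2y)
\end{equation}
converges locally uniformly and is bounded on $B\times Y$. If $q$ is a
polynomial times $dz^2$, then $|\nabla^kq|\le C_k\rho$ for every $k$,
by the Cauchy estimates on hyperbolic unit balls.

Let $\Lambda=\{\gamma\in\Gamma:\gamma_2=1\}$. This group, which may be
trivial, acts freely and discretely on $B$. The injectivity radius of
$\Lambda\backslash B$ is bounded below, so this surface is not the
thrice-punctured sphere. It therefore carries a nonzero integrable
holomorphic quadratic differential. The Poincar\'e series operator maps
the integrable holomorphic quadratic differentials on the disc
continuously onto those on $\Lambda\backslash B$ (see
\cite[Chapter III]{Kr}), and polynomials are dense in its domain. Hence
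there are a polynomial differential $q$ and a point $x_0\in B$ such
that
$$\Theta=\sum_{\gamma\in\Lambda}\gamma_1^*q
\quad\text{satisfies}\quad\Theta(x_0)\ne0 .$$

The fixed set of a nontrivial isometry of $Y$ is nowhere dense, and
$\Gamma$ is countable. So we can choose $y_0\in Y$ with
$\gamma_2y_0\ne y_0$ for all $\gamma\notin\Lambda$. Let
$\chi:Y\to[0,1]$ be smooth, supported in the ball of radius $r$ about
$y_0$, and equal to $1$ near $y_0$. The function
$$T(x,y)=\sum_{\gamma\notin\Lambda}|q|(\gamma_1x)\,\chi(\gamma_2y)$$
is continuous. By \eqref{eq:conv} and dominated convergence,
$T(x_0,y_0)\to0$ as $r\to0$. Fix $r$ and $\chi$ so that
$T(x_0,y_0)<|\Theta|(x_0)$. Then there are $c_1>0$ and a neighborhood
$\widetilde U$ of $(x_0,y_0)$ on which $\chi=1$ and
$|\Theta|-T\ge c_1$.

Let $f$ be a Busemann function on the symmetric space $Y$. It is smooth
and $|df|=1$. Define
$$Q_\lambda=\frac1\lambda\sum_{\gamma\in\Gamma}
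\gamma^*\big(\chi e^{i\lambda f}q\big).$$
By \eqref{eq:conv}, this series converges locally uniformly together
with all of its derivatives. It defines a leafwise differential on $M$
with $\eta(Q_\lambda)=O(1/\lambda)$. Its derivative across the leaves
is
$$\nabla^FQ_\lambda=i\sum_{\gamma\in\Gamma}
\gamma^*\big(\chi e^{i\lambda f}\,df\otimes q\big)+O(1/\lambda).$$
The terms with $\gamma\in\Lambda$ add up to
$i\chi e^{i\lambda f}df\otimes\Theta$, and the sum of the others has
norm at most $T$. Thus $|\nabla^FQ_\lambda|\ge c_1/2$ on $\widetilde U$
for all large $\lambda$. We take $U$ to be the image of $\widetilde U$
and $c=c_1^2/16$.
\end{proof}

\section{The curvature estimate}\label{sec:curv}

We return to the general setting of \S\ref{sec:diff}. For a smooth
function $\varphi$ on $M$ and a complex line $P\subset E$, put
$$L_P\varphi=\varphi-\tfrac12\tr_P\nabla^2\varphi .$$
We write $\bar\varphi$ for the mean value of $\varphi$ on $(M,g_0)$.

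\begin{theorem}[The curvature estimate]\label{thm:curv}
There is a constant $C_0$, depending only on $n$, with the following
property. Let $Q$ be a leafwise differential and $\varphi$ a smooth
function such that
\begin{equation}\label{eq:hyp}
L_P\varphi\le G_Q(P)\qquad\text{for every complex line }P\subset E .
\end{equation}
Let $A$ be an upper bound for the $C^2$ norms of $Q$ and $\varphi$ on
$(M,g_0)$. Put
$$u=C_0\,\eta(Q)^2-\varphi,\qquad
g_\eps=g_0+\eps\re Q+\eps^2u\,g_B .$$
Then for $0<\eps\le\eps_0$ the tensor $g_\eps$ is a Riemannian metric,
and
$$-1-C_1\eps^3\le K(g_\eps)\le1 .$$
The positive constants $\eps_0$ and $C_1$ depend only on $A$ and
$\dim M$.
\end{theorem}

In the proof we write $h=\re Q$, $\eta=\eta(Q)$ and $K_\eps=K(g_\eps)$.
Two kinds of constants occur, and they must be kept apart. The letter
$C$ denotes a constant depending only on $n$. The constants implicit in
$O(\cdot)$, and in the phrase ``$\eps$ small'', depend only on $A$ and
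$\dim M$. All Taylor expansions are uniform in this sense, because the
curvature of $g_0+k$ at a point is a smooth function of $k$,
$\nabla k$, $\nabla^2k$ and the curvature of $g_0$ at that point.

The splitting $E\oplus F$ is orthogonal for $g_\eps$, and
$g_\eps|_F=g_Y$. It follows that the slices $\{x\}\times Y$ remain
totally geodesic and isometric to $Y$. It also follows that a vector
$p\in T_yY$ defines a normal field along $B\times\{y\}$ that is
parallel for the normal connection. The second fundamental form of
this leaf in the direction $p$ is
\begin{equation}\label{eq:II}
\mathrm{II}_p=-\tfrac12(\nabla_pg_\eps)|_E
=-\tfrac\eps2\nabla_ph-\tfrac{\eps^2}2\,du(p)\,g_B .
\end{equation}

We begin with planes tangent to the leaves.

\begin{lemma}\label{lem:tangent}
For a suitable $C_0=C_0(n)$, small $\eps$, and every $2$-plane
$P\subset E$,
$$-1+\tfrac12s(P)^2-O(\eps^3)\le K_\eps(P)\le0 .$$
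\end{lemma}

\begin{proof}
The upper bound holds because $K_B\le-1/4$. Write $s=s(P)$, and let
$P'$ be the complex line given by \eqref{eq:near}.

The metric induced on a leaf is $g_B+\eps h+\eps^2ug_B$. Its sectional
curvature at $P$ is
\begin{equation}\label{eq:leaf}
K_B(P)+\eps K_1(P)+\eps^2K_2(P)
-\eps^2\big(uK_B(P)+\tfrac12\tr_P\nabla^2u\big)+O(\eps^3).
\end{equation}
Here $K_1$ and $K_2$ are the Taylor coefficients for the metric
$g_B+\eps h$, and the term in $u$ is the first variation of curvature
under a conformal change. The coefficients $K_1$ and $K_2$ are
respectively linear and quadratic in the $2$-jet of $h$ \emph{along the
leaf}, and they depend smoothly on $P$. By Lemma~\ref{lem:basic}(3) we
have $K_1(P')=0$. Therefore
$$|K_1(P)|\le C\eta s,\qquad |K_2(P)|\le C\eta^2 .$$

By the Gauss equation and \eqref{eq:II}, $K_\eps(P)$ is the sum of
\eqref{eq:leaf} and
\begin{equation}\label{eq:gauss}
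-\frac{\eps^2}4\sum_p\det\big((\nabla_ph)|_P\big)+O(\eps^3).
\end{equation}
Replace $P$ by $P'$ in \eqref{eq:gauss} and in the term of
\eqref{eq:leaf} that contains $u$. This causes an error $O(\eps^2s)$.
Lemma~\ref{lem:basic}(1), applied to $\nabla_pQ$, turns the main term
of \eqref{eq:gauss} into $\eps^2G_Q(P')$. Since $K_B(P')=-1$, the term
in $u$ becomes $\eps^2(C_0\eta^2-L_{P'}\varphi)$. Using \eqref{eq:K0}
and \eqref{eq:hyp}, we obtain
$$K_\eps(P)\ge-1+\tfrac34s^2-C\eps\eta s+(C_0-C)\eps^2\eta^2
-O(\eps^2s)-O(\eps^3).$$
Now
$$C\eps\eta s\le\tfrac18s^2+2C^2\eps^2\eta^2,\qquad
O(\eps^2s)\le\tfrac18s^2+O(\eps^4).$$
The lemma follows with $C_0=C+2C^2$.
\end{proof}

Next we show that the least curved planes do not tilt to first order.
Let $\cR$ be the curvature tensor of $g_\eps$, viewed as a symmetric
bilinear form on $\Lambda^2TM$. We choose its sign so that
$K_\eps=\cR(\omega,\omega)$ on unit decomposable bivectors.

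\begin{lemma}\label{lem:tilt}
Let $\xi\in\Lambda^2E$ be a decomposable bivector spanning the plane
$P$, and let $\zeta\in E\wedge F$. Then
$$|\cR(\xi,\zeta)|\le O\big(\eps s(P)+\eps^2\big)\,|\xi|\,|\zeta| .$$
\end{lemma}

\begin{proof}
Let $v,w$ be a $g_0$-orthonormal basis of $P$ that satisfies
\eqref{eq:near}, and let $c\in E$ and $p\in F$ be unit vectors. The
connection induced on the leaf differs from that of $g_B$ by $O(\eps)$.
So the Codazzi equation and \eqref{eq:II} give
$$\cR(v\wedge w,c\wedge p)=\pm\frac\eps2
\Big((\nabla_v\nabla_ph)(w,c)-(\nabla_w\nabla_ph)(v,c)\Big)+O(\eps^2).$$
The expression in parentheses is linear in $w$. By
Lemma~\ref{lem:basic}(2), applied to $\nabla_pQ$, it vanishes when
$w=Jv$. By \eqref{eq:near} it is therefore $O(s(P))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
In this proof norms are taken in $g_\eps$. Let $\omega$ be a unit
decomposable bivector, and split it orthogonally as
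$$\omega=\xi+\zeta+\theta\in\Lambda^2E\oplus(E\wedge F)\oplus\Lambda^2F .$$
Both $\xi$ and $\theta$ are decomposable. Let $s$ be the value of
$s(\cdot)$ on the plane of $\xi$, with $s=0$ if $\xi=0$. The component
of the equation $\omega\wedge\omega=0$ in
$\Lambda^2E\wedge\Lambda^2F$ reads
$2\,\xi\wedge\theta+\zeta\wedge\zeta=0$. Hence
$$|\xi|\,|\theta|=|\xi\wedge\theta|=O(|\zeta|^2).$$

Since the slices $\{x\}\times Y$ are totally geodesic and isometric to
$Y$,
$$|\cR(\theta,\theta)|\le|\theta|^2,\qquad\cR(\theta,\zeta)=0 .$$
The terms $\cR(\zeta,\zeta)$ and $\cR(\xi,\theta)$ vanish for the
product metric $g_0$. Hence
$$|\cR(\zeta,\zeta)|+2|\cR(\xi,\theta)|
\le O(\eps)\big(|\zeta|^2+|\xi||\theta|\big)\le\tfrac12|\zeta|^2$$
for small $\eps$. By Lemma~\ref{lem:tilt},
$$2|\cR(\xi,\zeta)|\le\tfrac12|\zeta|^2+O(\eps^2s^2+\eps^4)\,|\xi|^2 .$$
Adding these estimates gives
$$\big|\cR(\omega,\omega)-\cR(\xi,\xi)\big|
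\le|\zeta|^2+|\theta|^2+O(\eps^2s^2+\eps^4)\,|\xi|^2 .$$

Lemma~\ref{lem:tangent} says that
$$\big(-1+\tfrac12s^2-O(\eps^3)\big)|\xi|^2\le\cR(\xi,\xi)\le0 .$$
For small $\eps$, the term $\tfrac12s^2$ absorbs $O(\eps^2s^2)$, and
the coefficient $O(\eps^2s^2+\eps^4)$ is at most $1$. Since
$|\xi|^2+|\zeta|^2+|\theta|^2=1$, we conclude that
$-1-O(\eps^3)\le\cR(\omega,\omega)\le1$.
\end{proof}

\begin{corollary}\label{cor:vol}
In the situation of Theorem~\ref{thm:curv}, suppose that
$$\bar\varphi-C_0\,\eta(Q)^2\ge a>0 .$$
Then for all small $\eps>0$ the metric
$\hat g_\eps=(1+C_1\eps^3)g_\eps$ satisfies
$$|K(\hat g_\eps)|\le1,\qquad
\Vol(M,\hat g_\eps)\le\big(1-\tfrac12a\eps^2\big)\Vol(M,g_0).$$
How small $\eps$ must be depends only on $a$, $A$ and $\dim M$.
\end{corollary}

\begin{proof}
The curvature bound follows from Theorem~\ref{thm:curv} by scaling.
Since $h$ is trace-free and $E$ has real dimension $2n$, the volume
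element of $g_\eps$ is that of $g_0$ multiplied by
$$1+\eps^2\big(nu-\tfrac14|h|^2\big)+O(\eps^3).$$
We have $\bar u\le-a$, and the rescaling changes volumes by a factor
$1+O(\eps^3)$. So the ratio of the two volumes is at most
$1-na\eps^2+O(\eps^3)$.
\end{proof}

\section{Finishing the proofs}

\subsection{The locally symmetric case}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $g_0=g_{\min}$, and let $U$, $c$ and $Q_\lambda$ be given by
Proposition~\ref{prop:osc}. Choose a smooth function $\varphi\ge0$ with
compact support in $U$, not identically zero. After multiplying it by a
small constant, we have $L_P\varphi\le c$ for every complex line $P$.
Then \eqref{eq:hyp} holds for $Q_\lambda$ for all large $\lambda$.
Indeed, over $U$ we have $G_{Q_\lambda}\ge c$, and elsewhere
$L_P\varphi=0\le G_{Q_\lambda}$.

The function $\varphi$ does not depend on $\lambda$. We may therefore
fix $\lambda$ so large that $C_0\eta(Q_\lambda)^2\le\bar\varphi/2$. By
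Corollary~\ref{cor:vol}, for all small $\eps>0$ the metric
$\hat g_\eps$ has $|K|\le1$ and smaller volume than $g_{\min}$. These
metrics converge smoothly to $g_{\min}$ as $\eps\to0$.
\end{proof}

\subsection{The uniform estimate}

To prove Theorem~\ref{thm:B} we must work with metrics on $N$ that
nearly realize $\MinVol(N)$. These may be collapsed, so the constants
cannot depend on the injectivity radius. We use two known facts about a
closed connected Riemannian $m$-manifold $N$ with $|K|\le1$.
\begin{itemize}
\item (Gromov \cite{Gr1}, Ruh \cite{Ru}.) There is $d_m>0$ such that
$N$ is an infranilmanifold if its diameter is less than $d_m$. In that
case $\MinVol(N)=0$.
\item (Cheeger--Gromov \cite{CG}.) Let $f_0$ be an $L$-Lipschitz
function on $N$, and let $t>0$. There is a smooth function $f$ with
$|f-f_0|\le t$ whose gradient and Hessian are bounded in terms of $m$,
$L$ and $t$ alone.
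\end{itemize}

\begin{lemma}\label{lem:functions}
There are constants $A_m,c_m>0$ with the following property. If $N$ is
as above and has diameter at least $d_m$, then there are smooth
functions $f$ and $\psi$ on $N$ such that
$$|\nabla f|+|\nabla^2f|+\|\psi\|_{C^2}\le A_m,\qquad
0\le\psi\le|\nabla f|^2,\qquad\bar\psi\ge c_m .$$
\end{lemma}

\begin{proof}
All constants in this proof depend only on $m$. Put $r=d_m/2$, and let
$Z\subset N$ be a maximal $2r$-separated set. Let $f$ be a smoothing of
$d(\cdot,Z)$ with error at most $r/4$. For each $z\in Z$ there is a
minimizing segment of length $r$ starting at $z$. Along it $d(\cdot,Z)$
increases by $r$, so $f$ increases by at least $r/2$. Hence
$|\nabla f|\ge1/2$ at some point $z'$ of the segment. By the Hessian
bound, $|\nabla f|^2\ge1/5$ on the ball $B(z',r')$, for some constant
$r'\in(0,r]$.

The balls $B(z,2r)$ cover $N$, and
$B(z',r')\subset B(z,2r)\subset B(z',3r)$. By the Bishop--Gromov
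inequality, this cover has bounded multiplicity, and
$\Vol B(z',3r)$ is at most a constant times $\Vol B(z',r')$. So the set
where $|\nabla f|^2\ge1/5$ has at least a fixed proportion of the
volume of $N$.

The function $|\nabla f|^2$ has bounded Lipschitz constant. Let
$\psi_1$ be a smoothing of it with error at most $1/50$. Fix a smooth
function $\beta:\R\to[0,1/20]$ that vanishes on $(-\infty,1/10]$ and
equals $1/20$ on $[3/20,\infty)$. Put $\psi=\beta\circ\psi_1$. Where
$\psi>0$ we have $|\nabla f|^2\ge2/25>\psi$. Where
$|\nabla f|^2\ge1/5$ we have $\psi=1/20$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\MinVol(N)=0$, the statement follows from \eqref{eq:sub}.
Otherwise let $g_N$ be any metric on $N$ with $|K|\le1$. Its diameter
is at least $d_m$, so Lemma~\ref{lem:functions} provides $f$ and
$\psi$.

Fix a hyperbolic surface $\Sigma_0$ of genus $2$ and a nonzero
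holomorphic quadratic differential $q$ on it. Fix also a smooth
function $b\ge0$ on $\Sigma_0$, not identically zero, with
$$b-\tfrac12\Delta b\le\tfrac14|q|^2 .$$
A small bump function supported away from the zeros of $q$ will do. The
surface $\Sigma$ covers $\Sigma_0$, and we lift the metric, $q$ and $b$
to it. This changes neither their pointwise bounds nor the mean
$\bar b$.

On $\Sigma\times N$, with the product metric, put
$$Q=\frac1\lambda e^{i\lambda f}q,\qquad\varphi=b\,\psi .$$
The only complex line in $E$ at each point is $P=E$, and
$$L_P\varphi=\psi\big(b-\tfrac12\Delta b\big)
\le\tfrac14|\nabla f|^2|q|^2=G_Q(P).$$
Thus \eqref{eq:hyp} holds. Moreover $\bar\varphi\ge\bar b\,c_m$, and
$\eta(Q)$ is a fixed constant divided by $\lambda$. So we can choose
$\lambda$, depending only on $m$, such that
$$\bar\varphi-C_0\eta(Q)^2\ge\tfrac12\bar b\,c_m .$$
With this choice the $C^2$ norms of $Q$ and $\varphi$ are bounded in
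terms of $m$. Corollary~\ref{cor:vol} now gives $\delta_m>0$, depending
only on $m$, such that
$$\MinVol(\Sigma\times N)\le
(1-\delta_m)\,2\pi|\chi(\Sigma)|\,\Vol(N,g_N).$$
Taking the infimum over $g_N$ proves the theorem.
\end{proof}

\end{document}
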